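\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,parskip}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\p}[1]{\medskip\noindent\emph{#1}.}
\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\UConf}{UConf}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\braid}[1]{\B_{#1}}
\newcommand{\conf}[1]{\UConf_{#1}(\CC)}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\pin}{\mathrm{pinned}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
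\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title{Rigidity of local systems on configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the irreducible representations of the braid group $\braid{n}$ of dimension less than $2^{\lfloor n/5\rfloor}$, over any algebraically closed field. Up to a character, each is a distinguished composition factor of the twisted homology of a space of $k<n/10$ colored points in the punctured disk. The colors, together with an irreducible representation of a mixed braid group on $k$ strands, form a complete invariant. Earlier classifications reached dimension $n+1$. As consequences, we show that the Lawrence--Krammer representation has asymptotically the least dimension among faithful complex representations of $\braid{n}$, and we determine the monodromy of families of abelian varieties over $\conf{n}$ in a quadratic range.
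\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Let $\conf{n}$ be the space of $n$-element subsets of $\CC$, and let $\braid{n}=\pi_1(\conf{n})$ be the braid group, with standard generators $s_1,\ldots,s_{n-1}$. Fix an algebraically closed field $K$. All representations in this paper are finite dimensional over $K$, so they are the same thing as local systems on $\conf{n}$. For $\lambda\in K^*$, the \defn{twist} $\lambda\otimes V$ of a representation $V$ is obtained by multiplying the action of each $s_i$ by $\lambda$.

De Pool--Huxford--Minahan--Schillewaert \cite{DHMS} recently proved that for $n\geq5$ every irreducible non-cyclic homomorphism $\braid{n}\to\braid{m}$ is an automorphism modulo the center. We address the corresponding problem for linear targets. Here there are many irreducible homomorphisms, but we show that below an exponential threshold they all come from one geometric construction.

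\p{The construction} A \defn{color} is a pair $c=(\free,t_c)$ with $t_c\in K^*$, or a pair $c=(\pin,t_c)$ with $t_c\in K^*\smallsetminus\{1\}$. Let $\DD\subset\CC$ be a closed round disk. For a multiset $\bc$ of $k$ colors, let $\Conf_\bc$ be the space of configurations of $k$ distinct points of $\DD$ colored by $\bc$. Its fundamental group $\braid{\bc}\leq\braid{k}$ is the group of color-preserving braids. A \defn{label of size $k$} is such a multiset $\bc$ together with an isomorphism class $\rho$ of irreducible local systems on $\Conf_\bc$.

Let $Z$ be a set of $n$ punctures in the interior of $\DD$. Let $C_\bc(Z)\subset\Conf_\bc$ consist of the configurations whose pinned points lie in $Z$ and whose free points do not. A puncture carrying no colored point is \defn{vacant}. Now let $Z$ and the colored points move together. Let $w_c$ be the winding number of the function $\prod(x-z)$, where $x$ runs over the points of color $c$ and $z$ over the vacant punctures. Let $\calL$ be the tensor product of the pullback of $\rho$ with the rank one local system of monodromy $\prod_ct_c^{w_c}$. If $\bc$ has $m$ free points, the Borel--Moore homology groups
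\[
M_n(\bc,\rho)\coloneqq H_m^{\BM}\big(C_\bc(Z);\calL\big)
\]
form a local system as $Z$ varies, and hence a representation of $\braid{n}$. Theorem~\ref{mainthm:degree} singles out one composition factor $L_n(\bc,\rho)$ of this representation. Our main result is the following.

\begin{mainthm}\label{mainthm:dim}
Let $V$ be an irreducible representation of $\braid{n}$ with $\dim V<2^{\lfloor n/5\rfloor}$. Then
\[
V\cong\lambda\otimes L_n(\bc,\rho)
\]
for a unique $\lambda\in K^*$ and a unique label $(\bc,\rho)$ of size $k$ with $10k+5\leq n$.
\end{mainthm}

One free point gives the reduced Burau representation. One pinned point gives the Tong--Yang--Ma representation \cite{TYM}. Two free points of the same color give the Lawrence--Krammer representation \cite{Law90,Big01,Kra02}. Free points of a single color give Lawrence's representations \cite{Law90}, with coefficients in a representation of $\braid{k}$ as in Long \cite{Lon94}.

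\p{Degree} We say that a representation has \defn{degree at most $k$} if it is annihilated by
\[
(s_1-1)(s_3-1)\cdots(s_{2k+1}-1).
\]
Its \defn{degree} is the least such $k$. The next theorem has no hypothesis on the dimension. In it, $k_c$ denotes the multiplicity of $c$ in $\bc$.

\begin{mainthm}\label{mainthm:degree}
Let $k\geq0$ and $n\geq5k+5$. For each label $(\bc,\rho)$ of size $k$, the representation $M_n(\bc,\rho)$ has exactly one composition factor $L_n(\bc,\rho)$ of degree $k$, and its other composition factors have smaller degree. The map $(\bc,\rho)\mapsto L_n(\bc,\rho)$ is a bijection from labels of size $k$ to isomorphism classes of irreducible representations of degree $k$. Moreover,
\[
\dim L_n(\bc,\rho)=\frac{\dim\rho}{\prod_ck_c!}\,n^k\big(1+O(n^{-1/2})\big),
\]
where the implied constant depends only on $k$.
\end{mainthm}

Thus the irreducible representations of degree $k$ are indexed by a set that is independent of $n$. This parallels the indexing of the small representations of symmetric groups by partitions $(n-k,\mu)$; see James \cite{Jam83}. Every irreducible representation of $\braid{k}$ occurs in a label, so an arbitrary $\rho$ is unavoidable in any classification.

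\p{The assumption on the dimension} Some exponential bound is needed in Theorem~\ref{mainthm:dim}. Suppose that $\operatorname{char}K\neq2$, and let $e_1,\ldots,e_n$ be anticommuting elements with $e_i^2=1$. The formula $s_i\mapsto1+e_ie_{i+1}$ makes a simple module for the even Clifford algebra into an irreducible representation of dimension $2^d$, where $d=\lfloor(n-1)/2\rfloor$. All $2^d$ patterns of eigenvalues of $s_1,s_3,\ldots,s_{2d-1}$ occur, so no twist of it has degree less than $d$. We do not claim that the constant $1/5$ is optimal.

\p{Consequences in low dimensions} For $k\leq2$ the group $\braid{\bc}$ is cyclic, and the classification becomes a short list.

\begin{mainthm}\label{mainthm:list}
Let $\varepsilon>0$ and let $n$ be sufficiently large. Up to twist, an irreducible representation of $\braid{n}$ of dimension at most $(1-\varepsilon)n^2$ is one of the following:
\begin{itemize}
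\item the trivial representation;
\item the nontrivial composition factor of a reduced Burau representation;
\item a Tong--Yang--Ma representation; or
\item the composition factor of degree two of a Lawrence--Krammer representation, or of a representation induced from a character of the stabilizer of a pair of punctures.
\end{itemize}
The first three kinds have dimension at most $n$, and the last has dimension $(\frac12+o(1))n^2$.
\end{mainthm}

\begin{mainthm}\label{mainthm:faithful}
The least dimension of a faithful complex representation of $\braid{n}$ is $(\frac12+o(1))n^2$.
\end{mainthm}

\p{Consequences for holomorphic maps} Farb \cite{Far23} proposes that the classical maps between moduli spaces are rigid. This is proved for maps $\conf{n}\to\conf{m}$ with $n\geq5$ in \cite{DHMS}. For recent work on maps from moduli spaces of curves to the moduli space $\calA_h$ of principally polarized abelian varieties, see Morris \cite{Mor26} and Zhong \cite{Zho26}. For maps from $\conf{n}$ we obtain the following.

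\begin{mainthm}\label{mainthm:holo}
Let $\varepsilon>0$, let $n$ be sufficiently large, and let $h\leq(\frac14-\varepsilon)n^2$. Let $\conf{n}\to\calA_h$ be a holomorphic map of orbifolds. On some finite index subgroup of $\braid{n}$, its monodromy on $\CC^{2h}$ is a direct sum of trivial representations and of eigenspaces in the first cohomology of the smooth projective curves $y^d=\prod_i(x-z_i)$, for various $d$.
\end{mainthm}

\p{Prior results on representations of braid groups} Formanek \cite{For96} classified the irreducible complex representations of dimension at most $n-1$. Dimension $n$ was settled by Sysoeva \cite{Sys01} and Formanek--Lee--Sysoeva--Vazirani \cite{FLSV}. Sysoeva \cite{Sys21} later showed that there are none of dimension $n+1$ when $n\geq10$. We know of no classification beyond this for general $n$. Birman--Brendle \cite{BB05} ask how many representations arise from the Long--Moody construction, of which $M_n(\bc,\rho)$ is a homological form; see also Bigelow--Tian \cite{BT08}. Souli\'e \cite{Sou19} showed that this construction produces polynomial functors. Theorem~\ref{mainthm:dim} is a converse for a single braid group. It says nothing about non-split extensions, and it does not settle the classification of reducible homomorphisms $\braid{n}\to\braid{m}$ proposed in \cite{DHMS}.

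\p{Prior ideas used in the proof} Studying the images of the operators $s_i-1$ goes back to Formanek, and the two cases of Lemma~\ref{lem:degreeone} are those of Sysoeva's friendship graphs \cite{Sys01}. Counting with commuting subgroups that are permuted by conjugation is in the spirit of totally symmetric sets \cite{CKM}. The surgery in Lemma~\ref{lem:surgery} is a variant of Hatcher's \cite{Hat91}. Lemma~\ref{lem:cells} is due to Bigelow \cite{Big04}. Proposition~\ref{prop:top} is modeled on the usual way of recovering a simple module from an idempotent truncation.

\p{Overview of the paper and notation} Section~\ref{section:arcs} fixes the subgroups $H,P,Q,R$ of $\braid{n}$ and the element $N$ of the group algebra, and proves two topological lemmas.

Section~\ref{section:one} classifies the representations of degree one. The modules $F_c$ and $E_c$ are defined there.

Section~\ref{section:local} is the heart of the paper. It shows that an irreducible representation $V$ of degree $k$ is determined by one composition factor $\Top(V)$ of its restriction to the stabilizer of $k$ small disks.

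Section~\ref{section:homology} computes this invariant for $M_n(\bc,\rho)$, and Section~\ref{section:proofB} proves Theorem~\ref{mainthm:degree}.

Section~\ref{section:proofA} bounds the degree in terms of the dimension and proves Theorem~\ref{mainthm:dim}. Section~\ref{section:consequences} derives Theorems~\ref{mainthm:list}, \ref{mainthm:faithful} and~\ref{mainthm:holo}.

\section{Arcs and disks}\label{section:arcs}

We view $\braid{n}$ as the mapping class group of $\DD$ with punctures $z_1<\cdots<z_n$ on the real axis. We refer to \cite{FM} for background.

\p{Arcs} An \defn{arc} is an embedded path joining two distinct punctures and meeting no other. We write $s_\alpha$ for the half-twist about an arc $\alpha$, so that $s_i$ corresponds to $[z_i,z_{i+1}]$. An \defn{arc system} $A$ is a set of pairwise disjoint arcs; in particular they share no endpoints. We set
\[
N_A\coloneqq\prod_{\alpha\in A}(s_\alpha-1)\in K\braid{n}.
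\]
Any two systems of the same size differ by a braid. Hence a representation has degree at most $k$ if and only if it is killed by $N_A$ whenever $|A|=k+1$. This property passes to subquotients and direct sums.

\p{Disks} A \defn{$b$-disk} is an embedded closed disk $D$ containing exactly $b$ punctures, all in its interior. The braids supported in $D$ form a subgroup $\braid{D}\cong\braid{b}$. A \defn{disk system} is a union of pairwise disjoint $5$-disks. It is \defn{adapted} to $A$ if it contains every arc of $A$ and each disk contains exactly one. By the change of coordinates principle, $\braid{n}$ acts transitively on adapted pairs of a given size.

\p{Standard notation} Fix $k\geq0$ with $n\geq5k+5$. Let $D_i$ be a round $5$-disk containing $z_{5i-4},\ldots,z_{5i}$, and let $\beta_i=[z_{5i-3},z_{5i-2}]$. We set
\[
\calD_0=D_1\cup\cdots\cup D_k,\qquad A_0=\{\beta_1,\ldots,\beta_k\},\qquad N=N_{A_0}.
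\]
We use four subgroups of $\braid{n}$ throughout the paper:
\begin{itemize}
\item $H=\braid{D_1}\times\cdots\times\braid{D_k}$;
\item $P$, the stabilizer of $\calD_0$, in which $H$ is normal;
\item $Q$, the stabilizer of $A_0$, which commutes with $N$; and
\item $R$, the normal subgroup of $Q$ generated by the half-twists about arcs disjoint from $A_0$.
\end{itemize}
If $V$ has degree at most $k$, then $R$ acts trivially on $NV$. Collapsing each disk, or each arc, to a point and forgetting the remaining punctures gives homomorphisms $P\to\braid{k}$ and $Q\to\braid{k}$. They agree on $P\cap Q$, and $P\cap Q$ surjects onto $\braid{k}$.

\begin{lemma}\label{lem:stab}
We have $Q=(P\cap Q)R$ and $\ker(P\to\braid{k})=H(R\cap P)$.
\end{lemma}

\begin{proof}
The quotient of $\ker(Q\to\braid{k})$ by the half-twists $s_{\beta_i}$ is the braid group on $n-2k\geq2$ strands of the $k$-punctured disk $\Sigma$. Killing the half-twists in this group gives the fundamental group of a symmetric power of $\Sigma$, which is $H_1(\Sigma;\ZZ)$. This is generated by the classes of braids that push one puncture around one $\beta_i$, and such a braid can be chosen inside $D_i$. Therefore
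\[
\ker(Q\to\braid{k})=(H\cap Q)R.
\]
The first equality follows because $P\cap Q\to\braid{k}$ is surjective. For the second, an element of $\ker(P\to\braid{k})$ preserves each $D_i$. After multiplying it by an element of $H$, we may assume that it preserves each $\beta_i$. It then lies in $HR$, and since it lies in $P$, it lies in $H(R\cap P)$. The reverse inclusion is clear.
\end{proof}

\p{Triangle moves} Let $\alpha\in A$. Let $U$ be a $3$-disk that contains $\alpha$ and is disjoint from the other arcs of $A$. Suppose that $\alpha',\alpha''\subset U$ are arcs meeting only in a common endpoint. Then $s_{\alpha'}$ and $s_{\alpha''}$ generate $\braid{U}$, and so
\begin{equation}\label{eq:triangle}
s_\alpha-1\in(s_{\alpha'}-1)K\braid{U}+(s_{\alpha''}-1)K\braid{U}.
\end{equation}
Let $A'$ and $A''$ be the systems obtained by replacing $\alpha$ with $\alpha'$ and with $\alpha''$. We say that the pair $A',A''$ is obtained from $A$ by a \defn{triangle move}.

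Let $\calD$ be a union of disjoint closed disks whose boundaries avoid the punctures and are transverse to $A$. A \defn{bridge} is a subarc of an arc of $A$ with both endpoints on $\partial\calD$ and with interior outside $\calD$. An arc with no bridges meets at most one disk of $\calD$. If it meets one, it consists of one segment in that disk and at most two segments running out to punctures.

\begin{lemma}\label{lem:surgery}
Suppose that $A$ has a bridge and that some puncture lies outside $\calD\cup A$. Then there is a triangle move for which $A'$ and $A''$ each meet $\partial\calD$ in fewer points than $A$ does. The disk $U$ may be chosen in an arbitrarily small neighborhood of the union of $\alpha$ and a path outside $\calD$.
\end{lemma}

\begin{proof}
Consider the union of $\calD$ with all components of $A\smallsetminus\calD$ other than bridges. Its components are contractible, so its complement is connected. In this complement, choose an embedded path from a puncture $p\notin\calD\cup A$ to a bridge, avoiding the other punctures. Stop it at the first point $x$ where it meets a bridge, and let $\alpha$ be the arc containing $x$.

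Let $U$ be a regular neighborhood of the union of $\alpha$ and the path. Let $\alpha'$ and $\alpha''$ run from $p$ alongside the path to $x$, and then along $\alpha$ to its two endpoints. Since $\alpha$ meets $\partial\calD$ on both sides of $x$, each of $\alpha'$ and $\alpha''$ meets $\partial\calD$ fewer times than $\alpha$ does.
\end{proof}

\section{Representations of degree one}\label{section:one}

Let $b\geq5$. We attach two $\braid{b}$-modules $F_c$ and $E_c$ to each color $c$.

\p{Free colors} For $c=(\free,t)$, let $F_c$ be the reduced Burau module. It has a basis $w_1,\ldots,w_{b-1}$ with
\begin{equation}\label{eq:burau}
s_iw_i=-tw_i,\qquad s_{i+1}w_i=w_i+w_{i+1},\qquad s_iw_{i+1}=w_{i+1}+tw_i,
\end{equation}
and $s_jw_i=w_i$ for $|i-j|\geq2$. The image of $s_i-1$ is $Kw_i$, and each $w_i$ generates $F_c$. Hence every proper submodule consists of fixed vectors. A fixed vector is determined by its first coordinate, by \eqref{eq:burau}. Let $E_c$ be the quotient of $F_c$ by its fixed vectors. It is irreducible and nontrivial, of dimension at least $b-2$.

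\p{Pinned colors} The stabilizer of $z_1$ is generated by $s_1^2,s_2,\ldots,s_{b-1}$. Let $\chi_t$ be its character sending $s_1^2$ to $t$ and the other generators to $1$. For $c=(\pin,t)$, let $E_c=F_c$ be the $b$-dimensional module induced from $\chi_t$. This is the Tong--Yang--Ma representation. Since $t\neq1$, the pure braid group acts on its $b$ coordinate lines by distinct characters, so it is irreducible.

In both cases $F_c$ has degree one, and $E_c$ is its only nontrivial composition factor. On $E_c$ the generator $s_1$ has determinant $-t_c$. The operator $s_1-1$ has rank one if $c$ is free and rank two if $c$ is pinned. Thus the modules $E_c$ are pairwise non-isomorphic.

\begin{lemma}\label{lem:degreeone}
Let $b\geq5$. Every irreducible representation $E$ of $\braid{b}$ of degree one is isomorphic to some $E_c$.
\end{lemma}

\begin{proof}
Let $W_i=(s_i-1)E\neq0$. Then $s_j$ acts trivially on $W_i$ for $|i-j|\geq2$. The braid relation gives $s_is_{i+1}W_i=W_{i+1}$ and $s_{i+1}s_iW_{i+1}=W_i$. The subspaces $W_i\cap W_{i+1}$ are translates of one another.

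\p{Case 1: $W_1\cap W_2=0$} Choose a nonzero $w_1\in W_1$ with $s_1w_1=-tw_1$ for some $t\in K^*$. Set $w_{i+1}=s_is_{i+1}w_i$. Then $w_i\in W_i$ and $s_iw_i=-tw_i$. Let $x=(s_{i+1}-1)w_i\in W_{i+1}$. Since $w_{i+1}=s_i(w_i+x)$, we have
\[
w_{i+1}-x=-tw_i+(s_i-1)x\in W_i\cap W_{i+1}=0.
\]
Both sides vanish, which gives \eqref{eq:burau}. So $E$ is a quotient of $F_{(\free,t)}$.

\p{Case 2: $W=W_1\cap W_2\neq0$} Since $s_3$ acts trivially on $W$, we have
\[
s_2W=s_2s_3W\subseteq W_3\qquad\text{and}\qquad s_2^{-1}W=(s_3s_2)^{-1}W\subseteq W_3.
\]
Comparing dimensions gives $s_2^{\pm1}W=W_2\cap W_3$, so $s_2^2$ preserves $W$. Choose a nonzero $z\in W$ with $s_2^2z=tz$, and let $v=s_1z\in W_1$. Then $s_jv=v$ for $j\geq3$. Since $s_1$ fixes $s_2^{\pm1}z$, we have
\[
s_1^{-1}s_2v=s_2s_1s_2^{-1}z=z,
\]
so $s_2v=v$. It follows that $s_1v=s_1s_2s_1z=s_2s_1s_2z=s_2^2z=tz$, and hence $s_1^2v=tv$. So $E$ is a quotient of the module induced from $\chi_t$. If $t\neq1$, then $E\cong E_{(\pin,t)}$. If $t=1$, then $E$ is the nontrivial composition factor of the permutation module, which is $E_{(\free,1)}$.
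\end{proof}

\section{Locality}\label{section:local}

In this section $n\geq5k+5$. The next proposition says that $N$ cannot distinguish the module generated under all of $\braid{n}$ from the module generated under $P$.

\begin{proposition}\label{prop:local}
Let $V$ be a representation of $\braid{n}$. Let $Y\subseteq V$ be a $P$-submodule such that $R$ acts trivially on $NY$. Let $S$ and $Y_1$ be the submodules generated by $NY$ under $\braid{n}$ and under $P$, respectively. Then $S$ has degree at most $k$, and $NS=NY_1$.
\end{proposition}

\begin{proof}
The group $P\cap Q$ preserves both $NY$ and $NY_1\subseteq NY$, and $R$ acts trivially on both. By Lemma~\ref{lem:stab}, both subspaces are $Q$-invariant. For a system $A=gA_0$ we may therefore define
\[
W(A)\coloneqq gNY=N_A\,gY,
\]
independently of $g$. These subspaces span $S$. A half-twist about an arc disjoint from $A$ acts trivially on $W(A)$.

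Suppose that $A',A''$ are obtained from $A$ by a triangle move in $U$. Choose a disk system adapted to $A$ that contains $U$. It is also adapted to $A'$ and $A''$. Write it as $g\calD_0$. Since $Y$ is $P$-invariant, the subspace $gY$ depends only on this disk system, and it is $\braid{U}$-invariant. By transitivity on adapted pairs, we may compute $W(A)$, $W(A')$ and $W(A'')$ by applying $N_A$, $N_{A'}$ and $N_{A''}$ to this one subspace. Now \eqref{eq:triangle} gives
\[
W(A)\subseteq W(A')+W(A'').
\]

Let $B$ be a system of at most $k+1$ arcs, and let $\calD$ be a union of disjoint $2$-disks around them. Since $n>2(k+1)+2k$, some puncture always lies outside $\calD\cup A$. By Lemma~\ref{lem:surgery} and induction on $|A\cap\partial\calD|$, the module $S$ is spanned by those $W(A)$ for which $A$ has no bridges. Fix such an $A$. Each of its $k$ arcs meets at most one disk of $\calD$. If $A$ misses one of the disks, then $N_BW(A)=0$. This always happens when $|B|=k+1$, so $S$ has degree at most $k$.

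Now take $B=A_0$, and suppose that $A$ meets all $k$ disks. Then each disk is met by exactly one arc. A regular neighborhood of $\calD\cup A$ consists of $k$ disjoint disks, each with at most four punctures. Enlarge these to a disk system adapted to both $A_0$ and $A$. This system equals $g\calD_0$ for some $g\in Q$. As $\calD_0$ is adapted to $g^{-1}A$, we have $g^{-1}A=hA_0$ for some $h\in H$. Thus $W(A)=ghNY\subseteq gY_1$, and
\[
NW(A)\subseteq NgY_1=gNY_1=NY_1.
\]
Hence $NS\subseteq NY_1$. The reverse inclusion holds because $Y_1\subseteq S$.
\end{proof}

If $V$ has degree at most $k$, then the hypothesis of Proposition~\ref{prop:local} holds for every $P$-submodule. This gives a complete invariant.

\begin{proposition}\label{prop:top}
Let $V$ be an irreducible representation of degree $k$. Counted with multiplicity, $V|_P$ has exactly one composition factor $\Top(V)$ that is not killed by $N$. If $V'$ is also irreducible of degree $k$ and $\Top(V)\cong\Top(V')$, then $V\cong V'$.
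\end{proposition}

\begin{proof}
We have $NV\neq0$. Let $Y\subseteq V$ be a minimal $P$-submodule with $NY\neq0$, and let $Y_0$ be the sum of its proper $P$-submodules. Then $NY_0=0$, so $Y/Y_0$ is irreducible. Apply Proposition~\ref{prop:local}. Irreducibility gives $S=V$, so $NV=NY_1\subseteq Y$. In particular $NY_1\neq0$, so $Y_1=Y$ by minimality, and therefore $NY\not\subseteq Y_0$. We have shown that $N$ kills $Y_0$ and $V/Y$ but not $Y/Y_0$. This proves the first statement, with $\Top(V)=Y/Y_0$.

Choose $Y'\subseteq V'$ in the same way, and identify $\Top(V)$ with $\Top(V')$. Let $Y''\subseteq Y\oplus Y'$ consist of the pairs with equal images in $\Top(V)$. Let $S\subseteq V\oplus V'$ be the $\braid{n}$-submodule generated by $NY''$. Proposition~\ref{prop:local} gives $NS\subseteq Y''$. Since $Y''$ surjects onto $Y$ and $Y'$, the module $S$ surjects onto $V$ and $V'$. If $V\not\cong V'$, this forces $S=V\oplus V'$. Then $NY\oplus0\subseteq Y''$, so $NY\subseteq Y_0$, a contradiction.
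\end{proof}

\section{The homological representations}\label{section:homology}

Fix a label $(\bc,\rho)$ of size $k$ with $m$ free points, and write $M=M_n(\bc,\rho)$. A braid acts on $M$ by applying an isotopy of $\DD$ to all the punctures and colored points, and transporting $\calL$ along the resulting paths.

\p{Cells} Let $J=[z_1,z_n]$. The configurations in $C_\bc(Z)$ that lie on $J$ form a closed subspace, which is a finite disjoint union of open $m$-cells. A \defn{cell} records the position of each pinned point, and the sequence of colors of the free points in each interval $(z_a,z_{a+1})$. We include the proof of the following lemma of Bigelow \cite[Lemma 3.1]{Big04}, because we need arbitrary coefficients.

\begin{lemma}\label{lem:cells}
The Borel--Moore homology of $C_\bc(Z)$ with coefficients in $\calL$ is concentrated in degree $m$. It is the direct sum, over all cells, of one copy of the fiber of $\calL$.
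\end{lemma}

\begin{proof}
Stratify $C_\bc(Z)$ by the number of points off $J$. Identify $\DD\smallsetminus J$ with $S^1\times(0,1]$. Consider a stratum with at least one point off $J$. Recording the largest second coordinate of these points, and rescaling it to $1$, identifies the stratum with a product $X\times(0,1]$. Such a product has vanishing Borel--Moore homology with any local coefficients. By the long exact sequence of a closed subspace, the inclusion of the union of the cells induces an isomorphism.
\end{proof}

We call the elements of the summand belonging to a cell the \defn{classes} of that cell. A colored point of a cell \defn{touches} $[z_j,z_{j+1}]$ if it is pinned at $z_j$ or $z_{j+1}$, or if it is free and lies in $(z_a,z_{a+1})$ with $|a-j|\leq1$.

\begin{lemma}\label{lem:Mdegree}
If no point of a cell touches $[z_j,z_{j+1}]$, then $s_j$ fixes the classes of that cell. If $n\geq5k+5$, then $M$ has degree at most $k$.
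\end{lemma}

\begin{proof}
Realize $s_j$ by an isotopy supported in a small disk around $[z_j,z_{j+1}]$. It fixes every colored point of the cell, and it exchanges two vacant punctures inside a disk containing no colored point. The transport of $\rho$ is trivial and each $w_c$ is zero. This proves the first statement. Each colored point touches at most one of the $k+1$ disjoint arcs belonging to $s_1,s_4,\ldots,s_{3k+1}$. So for every cell one of these arcs is untouched, and the second statement follows.
\end{proof}

\p{One colored point} Suppose that $k=1$, that $\rho$ is trivial, and that there are $b$ punctures. For a pinned color $c$, the module $M$ is induced from $\chi_{t_c}$. For a free color $c$, it has the intervals as a basis and is the usual homological model of the reduced Burau module \eqref{eq:burau}. In both cases $M\cong F_c$.

\p{One colored point in each of $k$ disks} Take $k$ disjoint round $b$-disks centered on the real axis, and assign to them colors $c_1,\ldots,c_k$ forming $\bc$. The configurations with one point of color $c_i$ in the $i$th disk form a closed subspace of $C_\bc(Z)$, which is a product. On it $\rho$ is trivial. For $x$ in the $i$th disk, the factor of $\prod(x-z)$ coming from punctures outside that disk has a continuous logarithm, and this persists while all points move within their own disks. Apply the K\"unneth formula, and Lemma~\ref{lem:cells} in each disk. We find that the Borel--Moore homology of this subspace maps isomorphically onto the span of the classes of the cells it contains. As a module for the product of the braid groups of the disks, this span is
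\begin{equation}\label{eq:kunneth}
(F_{c_1}\boxtimes\cdots\boxtimes F_{c_k})^{\oplus\dim\rho}.
\end{equation}

We apply this to $\calD_0$. Fix an ordering $c_1,\ldots,c_k$ of $\bc$. Let $P_\bc\leq P$ be the subgroup preserving the resulting coloring of $D_1,\ldots,D_k$. It is the preimage of $\braid{\bc}$, so we may regard $\rho$ as a representation of $P_\bc$. Let
\[
E_\bc\coloneqq E_{c_1}\boxtimes\cdots\boxtimes E_{c_k},
\]
an irreducible $H$-module. Conjugation by $P$ permutes the factors of $H$, up to inner automorphisms. Since the $E_c$ are pairwise non-isomorphic, the stabilizer in $P$ of the isomorphism class of $E_\bc$ is exactly $P_\bc$.

\p{Clifford theory} We use the following statements from \cite{Cli37}, which hold for finite dimensional representations of arbitrary groups. The restriction of an irreducible $P$-module to the normal subgroup $H$ is semisimple, and its irreducible summands are conjugate. The same holds for $P_\bc$. If $E_\bc$ extends to a $P_\bc$-module $X_\bc$, then
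\begin{equation}\label{eq:clifford}
\rho'\longmapsto\Ind_{P_\bc}^P(X_\bc\otimes\rho')
\end{equation}
is a bijection from irreducible representations of $P_\bc/H$ to irreducible $P$-modules that contain $E_\bc$, both taken up to isomorphism.

\begin{proposition}\label{prop:model}
Let $n\geq5k+5$. There is a subquotient $X_\bc$ of $M_n(\bc,1)|_{P_\bc}$ that extends $E_\bc$ and has the following property. For every $\rho$, the module $M_n(\bc,\rho)|_P$ has exactly one composition factor not killed by $N$, counted with multiplicity, and this factor is
\[
X(\bc,\rho)\coloneqq\Ind_{P_\bc}^P(X_\bc\otimes\rho).
\]
\end{proposition}

\begin{proof}
Let $Y\subseteq M$ be the image of the Borel--Moore homology of the configurations with exactly one colored point in each $D_i$. This is a $P$-submodule. Suppose that $N$ does not kill the classes of some cell. By Lemma~\ref{lem:Mdegree}, each $\beta_i$ is touched by a point of the cell. Such a point lies in $D_i$, by our choice of $\beta_i$. So the classes of this cell lie in $Y$, and therefore $N$ kills $M/Y$.

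The module $Y$ is a direct sum over the colorings of the disks, so it is induced from the summand $Y_\bc(\rho)$ belonging to our chosen coloring. The local system $\rho$ is pulled back from $\Conf_\bc$, and a braid in $P_\bc$ transports it through its image in $\braid{\bc}$. Hence
\[
Y\cong\Ind_{P_\bc}^P\big(Y_\bc(1)\otimes\rho\big).
\]
By \eqref{eq:kunneth}, the $H$-module $Y_\bc(1)$ has $E_\bc$ as a composition factor exactly once. Each of its other composition factors is trivial on some $\braid{D_i}$. By Clifford theory, exactly one $P_\bc$-composition factor $X_\bc$ of $Y_\bc(1)$ contains $E_\bc$, and it restricts to $E_\bc$. The others restrict to direct sums of $H$-modules that are each trivial on some $\braid{D_i}$. After tensoring with $\rho$ and inducing, they are killed by $N$. Finally, $X(\bc,\rho)$ is irreducible by \eqref{eq:clifford}, and $NE_\bc\neq0$.
\end{proof}

\section{The proof of Theorem~\ref{mainthm:degree}}\label{section:proofB}

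It remains to see that the modules $X(\bc,\rho)$ account for every possible value of $\Top(V)$.

\begin{lemma}\label{lem:alltops}
Let $n\geq5k+5$, and let $V$ be irreducible of degree $k$. Then $\Top(V)\cong X(\bc,\rho)$ for a unique label $(\bc,\rho)$ of size $k$.
\end{lemma}

\begin{proof}
The module $\Top(V)|_H$ is semisimple and is not killed by $N$. So it has an irreducible summand $E_1\boxtimes\cdots\boxtimes E_k$ in which every $E_i$ is nontrivial. Take two disjoint arcs in $D_i$ and one arc in each of the other disks. The corresponding element $N_A\in KH$ kills $V$, so $E_i$ has degree one. By Lemma~\ref{lem:degreeone}, each $E_i$ is some $E_{c}$. The multiset $\bc$ of these colors is determined by $\Top(V)$, and after conjugating we may assume that the summand is $E_\bc$. By \eqref{eq:clifford},
\[
\Top(V)\cong\Ind_{P_\bc}^P(X_\bc\otimes\rho')
\]
for a unique irreducible representation $\rho'$ of $P_\bc/H$.

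Let $r\in R\cap P$. Then $r\in P_\bc$, and $(r-1)N$ kills every representation of degree at most $k$. This applies to $V$, and to $M_n(\bc,1)$ by Lemma~\ref{lem:Mdegree}. Thus $r$ acts trivially on both $NX_\bc\otimes\rho'$ and $NX_\bc\neq0$, and so $\rho'(r)=1$. By Lemma~\ref{lem:stab}, the representation $\rho'$ factors through $\braid{\bc}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:degree}]
By Lemma~\ref{lem:Mdegree}, all composition factors of $M=M_n(\bc,\rho)$ have degree at most $k$. By Proposition~\ref{prop:top}, each factor of degree $k$ contributes exactly one composition factor of $M|_P$ not killed by $N$. Factors of smaller degree contribute none. So by Proposition~\ref{prop:model} there is exactly one factor $L_n(\bc,\rho)$ of degree $k$, and
\[
\Top(L_n(\bc,\rho))\cong X(\bc,\rho).
\]
Lemma~\ref{lem:alltops} and Proposition~\ref{prop:top} now show that every irreducible representation of degree $k$ is isomorphic to $L_n(\bc,\rho)$ for exactly one label.

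We turn to the dimension, for which we may assume that $n$ is large compared to $k$. Let $\mu=\dim\rho/\prod_ck_c!$. If there are $j$ pinned points and $m$ free points, then counting cells gives
\[
\dim M=\mu\,j!\,m!\binom nj\binom{n+m-2}{m}\leq\mu(n+k)^k.
\]
For the lower bound, let $b=\lfloor\sqrt n\rfloor$ and choose $b$ disjoint round $b$-disks. Let $G$ be the product of their braid groups. There are $b(b-1)\cdots(b-k+1)/\prod_ck_c!$ ways to color $k$ of these disks by $\bc$. Each way gives a $G$-submodule \eqref{eq:kunneth} of $M$, on which the uncolored disks act trivially. These submodules are independent, as they involve different cells. Each contains $\dim\rho$ composition factors $E_{c_1}\boxtimes\cdots\boxtimes E_{c_k}$, of dimension at least $(b-2)^k$. Such a factor is not killed by $N_A$ when $A$ has one arc in each colored disk. So it cannot come from a composition factor of $M$ of degree less than $k$. Therefore
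\[
\dim L_n(\bc,\rho)\geq\mu\,b(b-1)\cdots(b-k+1)(b-2)^k,
\]
and the estimate follows.
\end{proof}

\section{The proof of Theorem~\ref{mainthm:dim}}\label{section:proofA}

For a $5$-disk $D$, let $I_D$ be the augmentation ideal of the group algebra of the commutator subgroup $\braid{D}'$. This group is perfect by Gorin--Lin \cite{GL69}, so $I_D^2=I_D$. All half-twists in $\braid{D}$ are conjugate. Hence
\begin{equation}\label{eq:difference}
s_\alpha-s_\gamma\in K\braid{D}\cdot I_D\qquad\text{for all arcs }\alpha,\gamma\subset D.
\end{equation}
Let $r=\lfloor n/5\rfloor$. The \defn{depth} of a nonzero representation $V$ is the largest $k\leq r$ for which $I_{D_1}\cdots I_{D_k}V\neq0$. If $V$ has depth $k$, then the product of the ideals of any $k+1$ disjoint $5$-disks kills $V$. Twisting does not change the depth.

\begin{lemma}\label{lem:depth}
If $V$ has depth $k$, then $\dim V\geq2^k\binom rk$. In particular, if $\dim V<2^r$, then $n\geq10k+5$.
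\end{lemma}

\begin{proof}
Restrict $V$ to $\braid{D_1}'\times\cdots\times\braid{D_r}'$. Each composition factor is an external tensor product of irreducible modules. Call the set of indices where the tensor factor is nontrivial its support. The product $I_{D_1}\cdots I_{D_k}$ is idempotent and does not kill $V$, so it does not kill every composition factor. Hence some support contains $\{1,\ldots,k\}$. By the maximality of $k$, it equals this set. Braids permute the disks arbitrarily, so every $k$-element set is a support. A nontrivial irreducible module for a perfect group has dimension at least two. The inequality follows.

If $k\geq r/2$, then $\binom rk\geq2^{r-k}$, and so $\dim V\geq2^r$. Thus $\dim V<2^r$ implies $r\geq2k+1$.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $V$ be irreducible of depth $k$, and assume that $n\geq10k+5$. Then some twist of $V$ has degree $k$.
\end{lemma}

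\begin{proof}
Let $I=I_{D_1}\cdots I_{D_k}$ and $T=IV\neq0$. This is a $P$-submodule with $IT=T$. The last five punctures lie in a $5$-disk disjoint from $\calD_0$. By \eqref{eq:difference}, the generators $s_{n-2}$ and $s_{n-1}$ act equally on $T$. The group $P$ is generated by:
\begin{itemize}
\item the group $H$ and the braids exchanging consecutive disks of $\calD_0$;
\item the braid taking $z_{5k+1}$ once around $D_k$; and
\item the half-twists $s_{5k+1},\ldots,s_{n-1}$.
\end{itemize}
All of these except $s_{n-2}$ commute with $s_{n-1}$. So $s_{n-1}$ acts on $T$ as a $P$-module endomorphism.

Let $T_\lambda\neq0$ be a generalized eigenspace of this endomorphism. Let $Y=(s_{n-1}-\lambda)^jT_\lambda$, with $j\geq0$ maximal such that $Y\neq0$. Replacing $V$ by a twist, we may assume that $\lambda=1$. Every half-twist about an arc disjoint from $\calD_0$ is conjugate in $P$ to $s_{n-1}$, and so acts trivially on $Y$. Since $Y$ is a quotient of $T$, we have $IY=Y$. Since $I$ lies in the two-sided ideal of $KH$ generated by $N$, it follows that $NY\neq0$.

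\p{Claim} The group $R$ acts trivially on $NY$.

\p{Proof of claim} Apply Lemma~\ref{lem:surgery} to $\calD_0$ and a single arc disjoint from $A_0$. The resulting arcs are again disjoint from $A_0$. By induction, $R$ is generated by the half-twists $s_\delta$, where $\delta$ is disjoint from $A_0$ and has no bridges. For such a $\delta$, the complement of $\calD_0\cup\delta$ is connected and contains at least $n-5k-2\geq2k+2$ punctures. Choose disjoint arcs $\gamma_0,\ldots,\gamma_k$ in it. Their half-twists act trivially on $Y$, so for $y\in Y$ we have
\[
(s_\delta-1)Ny=(s_\delta-s_{\gamma_0})\prod_{i=1}^k(s_{\beta_i}-s_{\gamma_i})\,y.
\]
The $2k+2$ arcs appearing here are pairwise disjoint. We may enclose the $k+1$ pairs in disjoint $5$-disks. Since $V$ has depth $k$, the right side vanishes by \eqref{eq:difference}. This proves the claim.

The subspace $NY$ generates $V$. By the claim and Proposition~\ref{prop:local}, the degree of $V$ is at most $k$. It equals $k$ because $NY\neq0$.
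\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:dim}]
By Lemmas~\ref{lem:depth} and~\ref{lem:twist}, some $\lambda^{-1}\otimes V$ has degree $k$ with $10k+5\leq n$. By Theorem~\ref{mainthm:degree}, it is isomorphic to $L_n(\bc,\rho)$ for a unique label.

Suppose that $\lambda'^{-1}\otimes V$ has degree $k'$ with $10k'+5\leq n$. Take a common eigenvector in $V$ of the half-twists about $k+k'+1$ disjoint arcs. At most $k$ of its eigenvalues differ from $\lambda$, and at most $k'$ differ from $\lambda'$. Hence $\lambda=\lambda'$.
\end{proof}

\section{Low dimensions and holomorphic maps}\label{section:consequences}

\begin{proof}[Proof of Theorem~\ref{mainthm:list}]
For large $n$ we have $n^2<2^r$. So after twisting, our representation is some $L_n(\bc,\rho)$ whose degree and depth both equal some $k<r/2$. If $k\geq3$, then Lemma~\ref{lem:depth} shows that its dimension is at least $8\binom r3$, which exceeds $n^2$ for large $n$. Thus $k\leq2$, and $\dim\rho=1$ because $\braid{\bc}$ is cyclic.

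The cases $k=0$ and $k=1$ give the first three items. If $k=2$ and the colors are distinct, the dimension is $(1+o(1))n^2$ by Theorem~\ref{mainthm:degree}, which is too large. If the colors are equal, the dimension is $(\frac12+o(1))n^2$. For two free points, $M_n(\bc,\rho)$ is the homological form of the Lawrence--Krammer representation \cite{Big04}. For two pinned points, it is induced from a character of the stabilizer of a pair of punctures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:faithful}]
Bigelow \cite{Big01} and Krammer \cite{Kra02} proved that the generic Lawrence--Krammer representation, of dimension $\binom n2$, is faithful. For the lower bound, let $n$ be large and let $V$ be a representation with $\dim V\leq(\frac12-\varepsilon)n^2$. By Theorem~\ref{mainthm:list}, each composition factor of $V$ is a twist of the trivial module or of some $E_c$.

Let $G$ be the kernel of the reduced Burau representation over $\ZZ[t^{\pm1}]$. It is nontrivial for $n\geq5$ \cite{Big99}. It consists of pure braids, as one sees by setting $t=1$. Taking determinants shows that it meets the center trivially. So it embeds as an infinite normal subgroup of $\braid{n}/Z(\braid{n})$, which has finite index in the mapping class group of a punctured sphere. Such a subgroup contains a nonabelian free group \cite{Iva92}.

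The commutator subgroup $G'$ acts trivially on each composition factor of $V$, because pure braids act diagonally in the Tong--Yang--Ma representations. Thus $G'$ acts unipotently on $V$, and its image is nilpotent. Since $G'$ contains a nonabelian free group, $V$ is not faithful.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:holo}]
The monodromy $\braid{n}\to\Sp_{2h}(\ZZ)$ underlies a polarized variation of Hodge structure on a smooth quasi-projective variety. It is therefore semisimple, and the eigenvalues of $s_1$ are roots of unity \cite[Theorem 7.25 and Lemma 4.5]{Sch73}. By Theorem~\ref{mainthm:list}, each irreducible summand of $\CC^{2h}$ is a character $\lambda$ or a module $\lambda\otimes E_c$. In the second case, the eigenvalues of $s_1$ include $\lambda$. They also include $-\lambda t_c$ if $c$ is free, and $\pm\lambda\sqrt{t_c}$ if $c$ is pinned. So all the parameters $\lambda$ and $t_c$ are roots of unity.

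It follows that the characters $\lambda$ have finite image, and so does $E_c$ when $c$ is pinned or $t_c=1$. Pass to a finite index subgroup on which all of these are trivial. In the remaining case, $c$ is free and $t_c$ has order $d>1$. Then $E_c$ is an eigenspace of the deck group in the first cohomology of the smooth projective curve $y^d=\prod_i(x-z_i)$; see McMullen \cite{McM13}.
\end{proof}

\end{document}
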